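\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\rb}{\overline{\rho}}
\newenvironment{pf}[1][Proof]{\noindent\textbf{#1:}\par\noindent}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{Localization of Vertex-Reinforced Random Walks\\ on $\ZZ^d$ and on Products of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the linearly vertex-reinforced random walk on $\ZZ^d$ almost surely visits finitely many sites, in every dimension, and that the radius of its range has an exponential tail. This settles the lattice case of a conjecture of Volkov, previously known for $\ZZ$ and for trees. The result holds on every finite product of trees of bounded degree. The proof treats consecutive hyperplanes as a hierarchy of levels, each driven by the occupation measure of the level below, and rests on a martingale and summation by parts decomposition of weighted occupation measures.

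\medskip
\emph{Mathematics Subject Classification}: Primary: 60K35; Secondary: 60G42, 60J10.
\end{abstract}

\section{Introduction}

\subsection{Vertex-reinforced random walks}

Let $G$ be a connected, locally finite, simple graph with at least two vertices, and write $v\sim w$ for adjacency. To a path $(X_n)_{n\geq0}$ in $G$ we attach the local times, the weights and the neighbourhood weights
\[
\ell_n(v):=\sum_{k=0}^n 1_{\{X_k=v\}},\qquad Z_n(v):=1+\ell_n(v),\qquad N_n(v):=\sum_{w\sim v}Z_n(w).
\]
The vertex-reinforced random walk (VRRW) starts at a given vertex $X_0$ and moves according to
\begin{equation}\label{vrrw}
\PP(X_{n+1}=w\mid\mathcal F_n)=1_{\{w\sim X_n\}}\,\frac{Z_n(w)}{N_n(X_n)},\qquad \mathcal F_n:=\sigma(X_0,\ldots,X_n).
\end{equation}
This process, introduced by Pemantle \cite{P92}, is one of the basic examples of a chain interacting with its own occupation measure. It is said to \emph{localize} when its range $\{X_n:n\geq0\}$ is finite.

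Volkov \cite{V01} conjectured that the VRRW localizes almost surely on every graph of bounded degree. The purpose of this article is to prove this for the lattices $\ZZ^d$. To our knowledge the question was open for every $d\geq2$.

\subsection{Notation and conventions}

In the Cartesian product $\TT\times H$ of two graphs, two vertices are adjacent when they agree in one coordinate and are adjacent in the other. Suppose that $\TT$ is a rooted tree. The \emph{depth} $|v|$ of $v=(t,h)$ is the distance from $t$ to the root. If $|v|\geq1$, the \emph{parent} $v^-$ of $v$ is obtained by replacing $t$ with its parent, and $v$ is a \emph{child} of $v^-$. We write $v\approx v'$ when $v$ and $v'$ are adjacent and have the same tree coordinate, and we call them \emph{lateral} neighbours.

The neighbours of a vertex are thus its parent, its children and its lateral neighbours. If $v\approx v'$ and $|v|\geq 1$, then $v,v',(v')^-,v^-$ form a cycle of length four.

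The integer $\Delta\geq2$ is an upper bound on the degrees. The letter $c$ stands for a finite constant that depends on $\Delta$ only and may change at each occurrence. The ball of radius $R$ around $o$ is $B(o,R)$. We omit the time index when all quantities in a formula are taken at the same time.

\subsection{Examples}\label{secex}

Two families of graphs should be kept in mind.

\medskip
\emph{Lattices.} We have $\ZZ^d=\TT\times H$ with $\TT=\ZZ$ and $H=\ZZ^{d-1}$. The depth is the absolute value of one coordinate, and any of the $d$ coordinates may play this role. $\blacksquare$

\medskip
\emph{Products of trees.} More generally, let
\begin{equation}\label{prod}
G=\TT_1\times\cdots\times\TT_d\times F,
\end{equation}
where the $\TT_i$ are trees of bounded degree and $F$ is a finite connected graph, possibly a single vertex. This family contains the lattices, half-spaces, slabs and cylinders, and all trees of bounded degree. $\blacksquare$

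\subsection{Localization and interacting levels}

On finite graphs the occupation measure of the VRRW has been studied by stochastic approximation \cite{P92,B97}. Pemantle and Volkov \cite{PV99} proved that the walk on $\ZZ$ localizes almost surely, and Tarr\`es \cite{T04} showed that it ends up on exactly five sites. Volkov \cite{V01} proved almost sure localization on trees of bounded degree. On general graphs of bounded degree he obtained localization with \emph{positive} probability, a result extended by Bena\"{\i}m and Tarr\`es \cite{BT11}. Almost sure results on general graphs are available for sufficiently strong superlinear reinforcement \cite{CT17}, but they do not cover (\ref{vrrw}). We refer to \cite{P07} for a survey.

We keep the overall strategy of \cite{PV99,V01}. A walk that enters unexplored territory may be trapped there, so it cannot do so indefinitely. The difficulty is that the vertices just behind the frontier may carry very large weights and pull the walk back. On a tree a new vertex can be reached in only one way, and these weights can be compared through urns. On $\ZZ^d$ the frontier has unboundedly many vertices, and they reinforce one another along lateral edges.

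Our way of handling this resembles the method of Bercu, Del Moral and Doucet \cite{BDD} for interacting Markov chain Monte Carlo algorithms. In their setting the kernel of each level depends on the occupation measure of the level below. They split a weighted occupation measure into a martingale, a telescoping sum, and remainders that are controlled by the slow variation of the weights and of the kernel \cite[Proposition 3.4]{BDD}. The resulting local errors are then carried from one level to the next.

Our levels are consecutive hyperplanes. Two hypotheses of \cite{BDD} fail here: a level acts on itself and on the level below, and the frozen kernels are not uniformly ergodic. We build the telescoping sum from explicit ratios of local times, whereas a resolvent is used there.

\subsection{Contribution and organization of the paper}

The central estimate is the following. Given that the walk reaches a hyperplane, with probability bounded below it does so from a vertex that it has visited only once. To prove it we attach to each vertex near the frontier the ratio of its local time to a modified local time of its parent. The drift of this ratio consists of a source term, a dissipation term, and errors due to the other neighbours. After summation over the whole hyperplane, the errors are absorbed by the other terms. The total source is in turn comparable to the probability of the event we want. No union bound over the frontier is needed, so its size plays no role.

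The results are stated in section~\ref{secres}. Section~\ref{seclayer} defines the ratios, computes their drifts and establishes the decomposition of weighted occupation measures. Section~\ref{secent} states the central estimate, derives the main theorem from it, and then proves it. Section~\ref{secprod} treats the graphs (\ref{prod}).

\section{Statement of the results}\label{secres}

\subsection{A structural condition}

We work under the following assumption.

\medskip
\noindent\textbf{(G)} \emph{The graph is $G=\TT\times H$, where $\TT$ is a tree and $H$ is a connected graph, and all degrees of $G$ are at most $\Delta$. The tree is rooted at the first coordinate of $X_0$.}
\medskip

The graph $H$ may be infinite and may contain triangles. Each graph of section~\ref{secex} satisfies (G) once for each of its tree factors.

\subsection{A localization theorem}

\begin{theo}\label{main}
Under condition {\rm (G)}, there are constants $C<\infty$ and $\alpha>0$, depending only on $\Delta$, such that
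\[
\forall k\geq0\qquad \PP\Big(\sup_{n\geq0}|X_n|\geq k\Big)\leq C\,e^{-\alpha k}.
\]
\end{theo}

Applying this to each coordinate gives the announced result.

\begin{theo}\label{lattice}
On every graph of the form {\rm(\ref{prod})}, the VRRW has finite range almost surely. On $\ZZ^d$ with $X_0=0$, there are constants $C_d<\infty$ and $\alpha_d>0$ such that
\[
\forall k\geq0\qquad (2d+1)^{-k}\leq \PP\Big(\sup_{n\geq0}\Vert X_n\Vert_\infty\geq k\Big)\leq C_d\,e^{-\alpha_d k}.
\]
In particular, the number of sites of $\ZZ^d$ that are ever visited has moments of all orders.
\end{theo}

With a single tree factor and $F$ a point, we recover the finite range theorems of \cite{PV99} and \cite{V01}. Our proof uses the product structure. It does not settle Volkov's conjecture on arbitrary graphs of bounded degree, for instance on the triangular lattice.

\medskip
\emph{A toy example.} The main obstacle is already visible on one square. Let $y\approx y'$ have parents $x$ and $x'$, and run the walk on this four-cycle alone. Every second step chooses between $y$ and $x'$, so $Z_n(y)/(Z_n(y)+Z_n(x'))$ is a P\'olya urn martingale. If it starts small, it is likely to stay small, but no force pushes it down.

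Now suppose that we compare $Z(y)$ with $Z(x)$, as on a tree, and treat the steps from $y'$ to $y$ as an error. The accumulated relative error is the sum of $1/N(y')$ over the visits to $y'$, which diverges like $\log n$. The lateral steps around a square must therefore be compensated exactly. This is the purpose of the counters in definition~\ref{defD}. $\blacksquare$

\section{On the occupation measures of consecutive levels}\label{seclayer}

\subsection{Description of the levels}

Assume (G). Fix $m\geq2$ and a set $A$ of vertices of $\TT$ at depth $m$. Let $L_1:=A\times H$, let $L_2$ be the set of children of vertices of $L_1$, and let $L_3$ be the set of children of vertices of $L_2$. Throughout, $y,y',y''$ denote vertices of $L_1$, their parents are $x,x',x''$, and $z,z'$ denote vertices of $L_2$.

We also fix a number $0<\delta\leq1/(18\Delta)$, which will be chosen small in terms of $\Delta$. The constants $c$ do not depend on $\delta$.

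\begin{defi}\label{defD}
For $v\in L_1\cup L_2$, the counter $D_n(v)$ starts from $D_0(v)=2$. We set $D_{n+1}(v)=D_n(v)+1$ in the following two cases, and $D_{n+1}(v)=D_n(v)$ otherwise:
\begin{itemize}
\item[{\rm(a)}] $X_n=v^-$;
\item[{\rm(b)}] $v=y\in L_1$, $X_n=y'\approx y$, $D_n(y')\leq6D_n(y)$ and $X_{n+1}\in\{y,x'\}$.
\end{itemize}
The occupation ratio of $v$ and its truncation are
\[
\rho_n(v):=\frac{\ell_n(v)}{D_n(v)},\qquad \rb_n(v):=\rho_n(v)\wedge2\delta .
\]
For $y\in L_1$ we also put
\[
r_n(y):=\frac{\ell_n(y)}{Z_n(x)},\qquad s_n(y):=N_n(x)-D_n(y),\qquad \sigma_n(y):=\frac{s_n(y)}{s_n(y)+Z_n(x)}.
\]
\end{defi}

Every step counted by $D(y)$ lands on a neighbour of $x$. Also $N_0(x)\geq2$, since $x$ has a parent and a child. Hence $s_n(y)$ is \emph{nonnegative and nondecreasing}. Since every departure from $x$ is counted, we have
\begin{equation}\label{ZDN}
Z_n(x)\leq D_n(y)\leq N_n(x).
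\end{equation}
For a child $z$ of $y$ only case (a) occurs, and so
\begin{equation}\label{Dz}
D_n(z)=Z_n(y)+1_{\{X_n\neq y\}}.
\end{equation}

We follow the walk until the time
\[
\tau_0:=\inf\big\{n:\ X_n\in L_3\ \text{ or }\ \rho_n(v)>\delta\text{ for some }v\in L_1\cup L_2\big\}.
\]
Fix a deterministic horizon $n_*\geq1$ and let $\tau:=\tau_0\wedge n_*$, so that $\tau\geq1$. For a vertex $v$ and a nonnegative adapted process $f$, the mean weighted occupation of $v$ is
\[
W_v(f):=\EE\sum_{0\leq n<\tau}f_n\,1_{\{X_n=v\}}.
\]
There are finitely many paths of length $n_*$. All the expectations and all the sums over vertices below are therefore finite.

\subsection{Regularity properties of the occupation ratios}

The first proposition is deterministic. The left side of (\ref{square}) measures the failure of the urn identity of the toy example, and it is bounded by the quantities $\sigma$ that will produce dissipation.

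\begin{prop}\label{geom}
At every time $n<\tau$ and for every $y\in L_1$,
\begin{equation}\label{comp}
D(y)\leq3Z(x),\qquad \rho(y)\leq r(y)\leq3\rho(y)\leq3\delta,\qquad \frac{s(y)}{N(x)}\geq\frac{\sigma(y)}3 .
\end{equation}
Moreover, let $y'\approx y$. If $D(y')>6D(y)$, then $\sigma(y)\geq1/2$. If $D(y')\leq6D(y)$, then
\begin{equation}\label{square}
\frac{D(y)-Z(y)-Z(x')}{D(y)}\leq24\,\big(\sigma(y)+\sigma(y')\big).
\end{equation}
\end{prop}

\begin{pf}
Fix $y'\approx y$, and let $k<n$ be the last time, if any, at which a step from $y'$ was counted by $D(y)$. The number of such steps is at most
\[
\ell_k(y')\leq\delta D_k(y')\leq6\delta D_k(y)\leq 6\delta D_n(y).
\]
Thus $D(y)\leq1+Z(x)+6\Delta\delta D(y)\leq2Z(x)+D(y)/3$, that is, $D(y)\leq3Z(x)$. The rest of (\ref{comp}) follows from (\ref{ZDN}) and $N(x)=s(y)+D(y)$.

If $D(y')>6D(y)$, then $N(x)\geq Z(x')\geq D(y')/3>2D(y)$. Hence $s(y)\geq D(y)\geq Z(x)$ and $\sigma(y)\geq1/2$.

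To prove (\ref{square}), consider the weights of the neighbours of $x$ and of $x'$ that lie outside the square:
\[
O:=N(x)-Z(y)-Z(x'),\qquad O':=N(x')-Z(y')-Z(x).
\]
For $y''\approx y$ with $y''\neq y'$, the vertex $x''$ contributes to $O$, and $\ell(y'')\leq Z(x'')/2$ by (\ref{comp}). Therefore
\[
D(y)\leq1+Z(x)+\sum_{y''\approx y}\ell(y'')\leq Z(x)+Z(y')+O/2 .
\]
Subtracting this from $N(x)$, and arguing in the same way for $y'$, we get
\begin{align*}
s(y)&\geq [Z(y)+Z(x')]-[Z(x)+Z(y')]+O/2,\\
s(y')&\geq [Z(x)+Z(y')]-[Z(y)+Z(x')]+O'/2 .
\end{align*}
The brackets cancel in the sum, so $O\leq2s(y)+2s(y')$. It follows that
\[
D(y)-Z(y)-Z(x')=O-s(y)\leq s(y)+2s(y').
\]
The left side of (\ref{square}) is at most $1$, so we may assume that $\sigma(y)$ and $\sigma(y')$ are less than $1/2$. In that case
\[
s(y)\leq2\sigma(y)Z(x)\leq2\sigma(y)D(y),\qquad s(y')\leq2\sigma(y')D(y')\leq12\sigma(y')D(y),
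\]
and (\ref{square}) follows.
\end{pf}

We now bound the drifts $b_n(v):=\EE(\rb_{n+1}(v)-\rb_n(v)\mid\mathcal F_n)$. For $y'\approx y$, define the lateral error
\begin{equation}\label{defE}
E(y,y'):=\frac{1}{Z(x')}\Big(\sqrt\delta\,Z(x)^{-1/2}+r(y)\sigma(y)+\delta\sigma(y')\Big).
\end{equation}

\begin{prop}\label{drift}
At every time $n<\tau$, for $y\in L_1$,
\begin{align}
b(y)\leq{}&\Big(\frac1{Z(x)N(x)}-\frac{r(y)\sigma(y)}{36\,Z(x)}\Big)1_{\{X_n=x\}}\nonumber\\
&+c\sum_{y'\approx y}E(y,y')\,1_{\{X_n=y'\}}+\sum_{z:\,z^-=y}\frac{2\delta}{N(z)}\,1_{\{X_n=z\}},\label{by}
\end{align}
and for every child $z$ of $y$,
\begin{equation}\label{bz}
b(z)\leq\Big(\frac1{Z(y)N(y)}-\frac{\rho(z)}{4\,Z(y)}\Big)1_{\{X_n=y\}}+\sum_{z'\approx z}\frac{2\delta}{N(z')}\,1_{\{X_n=z'\}} .
\end{equation}
\end{prop}

\begin{pf}
The ratio of $v$ can change only when $X_n\sim v$, and $X_n\notin L_3$. Since $\rb_n=\rho_n$ and $\rb_{n+1}\leq\rho_{n+1}$, the drift $b(v)$ is at most that of $\rho(v)$. The truncation is used only when $D(v)<1/\delta$. In that case $\ell(v)\leq\delta D(v)<1$, so $v$ is unvisited and
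\begin{equation}\label{trunc}
b(v)\leq 2\delta/N(X_n).
\end{equation}

\emph{Steps from the parent.} If $X_n=v^-$, the drift of $\rho(v)$ equals
\[
\frac{\ell(v)+Z(v)/N(v^-)}{D(v)+1}-\frac{\ell(v)}{D(v)}
=\frac1{D(v)+1}\Big[\frac1{N(v^-)}-\rho(v)\Big(1-\frac{D(v)}{N(v^-)}\Big)\Big].
\]
For $v=y$ we have $1-D(y)/N(x)=s(y)/N(x)$ and $Z(x)\leq D(y)+1\leq4Z(x)$. With (\ref{comp}), this gives the first term of (\ref{by}). For $v=z$ the walk is at $y$, and
\begin{equation}\label{aty}
D(z)=Z(y)\leq2\ell(y)\leq6\delta Z(x)\leq6\delta N(y).
\end{equation}
Since $6\delta\leq1/2$, this gives the first term of (\ref{bz}).

\emph{Lateral steps in $L_1$.} Let $X_n=y'\approx y$, and note that $N(y')\geq Z(x')$. If $D(y)<1/\delta$, then $\delta\leq\sqrt\delta\,Z(x)^{-1/2}$ and (\ref{trunc}) suffices. Otherwise $1/D(y)\leq\sqrt\delta\,Z(x)^{-1/2}$, and there are two cases.

If $D(y')>6D(y)$, the counter $D(y)$ does not move. The drift of $\rho(y)$ is then
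\[
\frac1{N(y')}\Big(\frac1{D(y)}+\rho(y)\Big),
\]
and $\rho(y)\leq2r(y)\sigma(y)$ by proposition~\ref{geom}.

If $D(y')\leq6D(y)$, a step to $y$ adds $(1-\rho(y))/(D(y)+1)$ to $\rho(y)$, and a step to $x'$ subtracts $\rho(y)/(D(y)+1)$. By (\ref{square}), the drift is
\[
\frac{1+\rho(y)\,[D(y)-Z(y)-Z(x')]}{N(y')\,(D(y)+1)}
\leq\frac1{N(y')}\Big(\frac1{D(y)}+24\rho(y)\big(\sigma(y)+\sigma(y')\big)\Big).
\]
In all cases $b(y)\leq cE(y,y')$.

\emph{Steps from $L_2$.} Let $X_n=z$ be a child of $y$. Then $D(z)\geq\ell(z)/\delta>2$, so $y$ has been visited and $Z(y)\leq2\ell(y)$. The drift of $\rho(y)$ is $Z(y)/(N(z)D(y))\leq2\delta/N(z)$.

Finally, let $X_n=z'\approx z$. If $D(z)\geq1/\delta$, the drift of $\rho(z)$ is $Z(z)/(N(z')D(z))\leq2\delta/N(z')$. Otherwise (\ref{trunc}) applies.
\end{pf}

\subsection{A decomposition of weighted occupation measures}

We measure each vertex by the mean size of its ratio together with its total dissipation.

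\begin{defi}\label{defU}
For $y\in L_1$ and a child $z$ of $y$, set
\[
U(y):=\sup_{t}\EE\,\rb_t(y)+W_x\Big(\frac{r(y)\sigma(y)}{Z(x)}\Big),\qquad
U(z):=\sup_{t}\EE\,\rb_t(z)+W_y\Big(\frac{\rho(z)}{Z(y)}\Big),
\]
where the suprema run over all stopping times $t\leq\tau$.
\end{defi}

For every $y\in L_1$ and every vertex $v$ we have
\begin{equation}\label{elem}
\EE\, r_{\tau-1}(y)\leq c\,U(y),\qquad W_v\big(r(y)\,Z(v)^{-3/2}\big)\leq c\,U(y).
\end{equation}
Indeed, a counter grows by a factor of at most $3/2$ in one step, so $\rb_\tau(y)\geq\frac23\rho_{\tau-1}(y)\geq\frac29r_{\tau-1}(y)$. For the second bound, let $t_k$ be the time of the $k$-th visit to $v$. The left side is at most $3\sum_{k\geq1}(k+1)^{-3/2}\,\EE\,\rb_{t_k\wedge\tau}(y)$.

The lateral errors are incurred in $L_1$, whereas the dissipation takes place one level below. The next proposition moves a weighted occupation measure down by one level. It is our counterpart of \cite[Proposition 3.4]{BDD}.

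\begin{prop}\label{pivot}
Let $y\in L_1$, and let $y'=y$ or $y'\approx y$. Let $f$ be a nonnegative adapted process such that $n\mapsto Z_n(x)^2f_n$ is nondecreasing, and put $g:=f\,r(y')$. Then
\[
W_{y'}\Big(\frac f{Z(x')}\Big)\leq c\,\Big[\EE\, g_{\tau-1}+W_x\Big(\frac g{Z(x)}\Big)+W_{x'}\Big(\frac{g\,\sigma(y')}{Z(x')}\Big)\Big].
\]
\end{prop}

\begin{pf}
Let $w:=f/Z(x')$, so that $g=w\,\ell(y')$. Since $\ell_0(y')=0$, summation by parts gives
\[
\sum_{n<\tau}w_n1_{\{X_n=y'\}}=g_{\tau-1}+\sum_{1\leq n<\tau}\ell_{n-1}(y')\,(w_{n-1}-w_n).
\]
The process $Z(x)^2Z(x')\,w$ is nondecreasing. Hence $w_{n-1}\leq w_n$ unless $X_n\in\{x,x'\}$. In the latter case, with $k:=Z_n(X_n)\geq2$,
\[
w_{n-1}\leq\Big(\frac k{k-1}\Big)^3w_n\leq\Big(1+\frac{14}k\Big)w_n .
\]
Taking expectations, we obtain
\begin{equation}\label{abel}
W_{y'}(w)\leq\EE\, g_{\tau-1}+14\,W_x\Big(\frac g{Z(x)}\Big)+14\,W_{x'}\Big(\frac g{Z(x')}\Big).
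\end{equation}
This proves the claim when $y'=y$.

Suppose that $y'\approx y$. If $\sigma(y')<1/2$, then $N(x')=s(y')+D(y')\leq4Z(x')$. Before time $\tau$ we therefore always have
\begin{equation}\label{split}
\frac1{Z(x')}\leq\frac{2\sigma(y')}{Z(x')}+\frac4{N(x')} .
\end{equation}
As $x'\sim x$, the variables
\[
\frac{g_n}{Z_n(x)}\,1_{\{X_n=x'\}}\Big(1_{\{X_{n+1}=x\}}-\frac{Z_n(x)}{N_n(x')}\Big)
\]
are martingale increments. A step from $x'$ to $x$ leaves $r(y')$ unchanged and at most doubles $Z(x)$. On such a step, $g_n/Z_n(x)\leq8g_{n+1}/Z_{n+1}(x)$. Treating the index $n=\tau-1$ separately, we get
\[
W_{x'}\Big(\frac g{N(x')}\Big)=\EE\sum_{n<\tau}\frac{g_n}{Z_n(x)}1_{\{X_n=x',\,X_{n+1}=x\}}
\leq\EE\, g_{\tau-1}+8\,W_x\Big(\frac g{Z(x)}\Big).
\]
It remains to insert this and (\ref{split}) in the last term of (\ref{abel}).
\end{pf}

It follows that the lateral errors are small compared with the quantities $U$.

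\begin{prop}\label{lateral}
For $y'\approx y$ in $L_1$, we have $W_{y'}(E(y,y'))\leq c\sqrt\delta\,\big(U(y)+U(y')\big)$.
\end{prop}

\begin{pf}
The process $Z(x)\sigma(y)=Z(x)s(y)/(Z(x)+s(y))$ is nondecreasing, because $Z(x)$ and $s(y)$ are. Proposition~\ref{pivot} therefore applies to each of the weights $Z(x)^{-1/2}$, $r(y)\sigma(y)$ and $\sigma(y)$.

Taking $f=Z(x)^{-1/2}\leq1$ and using (\ref{elem}) for $y'$, we find
\[
W_{y'}\big(Z(x)^{-1/2}/Z(x')\big)\leq c\,U(y').
\]
For $f=r(y)\sigma(y)$, we use $g\leq3\delta\, r(y)\sigma(y)$ in the first two terms of proposition~\ref{pivot} and $g\leq3\delta\, r(y')$ in the third. This yields
\[
W_{y'}\big(r(y)\sigma(y)/Z(x')\big)\leq c\,\delta\,\big(U(y)+U(y')\big).
\]
Finally, we apply proposition~\ref{pivot} to the pair $(y',y')$ with $f=\sigma(y')\leq1$, and get
\[
W_{y'}\big(\sigma(y')/Z(x')\big)\leq c\,U(y').
\]
In view of (\ref{defE}), these three bounds give the result.
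\end{pf}

\section{An entrance theorem}\label{secent}

\subsection{Introduction}

We keep the setting of section~\ref{seclayer}. We assume in addition that, for each vertex of $A$, a child and a child of that child have been selected in $\TT$. For $y\in L_1$, let $y^+\in L_2$ and $y^{++}\in L_3$ be the corresponding descendants. Define
\[
\eta:=\inf\{n:X_n\in L_3\},\qquad
\mathcal A:=\big\{\eta<\infty,\ X_\eta=y^{++}\text{ and }\ell_\eta(y^+)=1\text{ for some }y\in L_1\big\}.
\]
The following theorem is the central estimate of the paper. It is proved in section~\ref{secprop}.

\begin{theo}\label{entrance}
We have $\PP(\eta<\infty)\leq c\,\PP(\mathcal A)$.
\end{theo}

To deduce theorem~\ref{main}, we need one result from the literature.

\begin{theo}[Volkov \cite{V01}]\label{volkov}
On every connected graph of bounded degree, and from every starting vertex, the VRRW has finite range with positive probability.
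\end{theo}

We use it in a uniform form. A walk with initial weights $Z_0$ is a process obeying (\ref{vrrw}) with $Z_{n+1}=Z_n+1_{\{X_{n+1}\}}$. The standard weights are $2$ at $X_0$ and $1$ elsewhere.

\begin{prop}\label{trap}
There are an integer $R\geq1$ and a number $p>0$, depending only on $\Delta$, with the following property. On a connected graph with degrees at most $\Delta$, start the walk at $o$, with $Z_0(o)=2$ and $Z_0\in\{1,2\}$ on $B(o,R+1)$. Then it stays in $B(o,R)$ forever with probability at least $p$.
\end{prop}

\begin{pf}
The probability of staying in $B(o,R)$ depends only on the rooted graph $B(o,R+1)$ and on its initial weights.

We first claim that, for standard weights, a single $R$ makes this probability positive on all graphs. Otherwise, for each $k$ there is a rooted graph $G_k$ on which it vanishes for all $R\leq k$. There are finitely many balls of each radius, so a subsequence of $(G_k)$ converges locally to a rooted graph with degrees at most $\Delta$. On the limit graph the probability vanishes for every $R$, contrary to theorem~\ref{volkov}.

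Fix this $R$. Let $\PP'$ be the law obtained by raising the initial weight from $1$ to $2$ on a set $K\subset B(o,R+1)\setminus\{o\}$. In terms of the standard weights, its density on $\mathcal F_n$ is
\[
\Lambda_n=\prod_{v\in K}Z_n(v)\ \prod_{k<n}\Big(1+\frac{\#\{v\in K:v\sim X_k\}}{N_k(X_k)}\Big)^{-1}\ \geq\ \prod_{v\in K}e^{M_n(v)-1},
\]
where
\[
M_n(v):=\sum_{k<n}\Big(\frac{1_{\{X_{k+1}=v\}}}{Z_k(v)}-\frac{1_{\{X_k\sim v\}}}{N_k(X_k)}\Big).
\]
Here we used $\sum_{1\leq j<Z}1/j\leq1+\log Z$. Martingales of this kind are standard for the VRRW; see \cite{T04}. Under $\PP$ we have $\EE M_n(v)^2\leq\sum_{j\geq1}j^{-2}$, so $M_n(v)$ converges and $\liminf\Lambda_n>0$ almost surely. By Fatou's lemma, staying in $B(o,R)$ has positive probability under $\PP'$ too. We take for $p$ the minimum over the finitely many balls and sets $K$.
\end{pf}

\begin{pf}[Proof of theorem~\ref{main}]
Let $m\geq2$ and $k:=m+R+3$. Let $A$ be the set of vertices of $\TT$ at depth $m$ that have a descendant at depth $k$. For each of them choose a path down to depth $k$, and use its first two steps to define $y^+$ and $y^{++}$. Write $S:=\sup_n|X_n|$. The walk cannot reach depth $k$ before time $\eta$, so $\{S\geq k\}\subset\{\eta<\infty\}$.

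On $\mathcal A$, at time $\eta$, the vertex $X_\eta$ and its parent have weight $2$. All other vertices of $L_3$, and all proper descendants of vertices of $L_3$, have weight $1$. With conditional probability at least $(\Delta+1)^{-R-1}$, the next $R+1$ steps follow the chosen path to a vertex $o$ of depth $k$.

The ball $B(o,R+1)$ consists of vertices of $L_3$ and their descendants, so at that moment all its weights are $1$ or $2$. By proposition~\ref{trap}, the walk then stays in $B(o,R)$ with conditional probability at least $p$. Together with theorem~\ref{entrance}, this gives
\[
\PP(k\leq S\leq k+R)\ \geq\ p\,(\Delta+1)^{-R-1}\,\PP(\mathcal A)\ \geq\ \gamma\,\PP(S\geq k),
\]
where $\gamma>0$ depends only on $\Delta$. Thus $\PP(S\geq k+R+1)\leq(1-\gamma)\,\PP(S\geq k)$ for all $k\geq R+5$, and the theorem follows by iteration.
\end{pf}

\subsection{Propagation across the levels}\label{secprop}

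We introduce the totals
\[
U_1:=\sum_{y\in L_1}U(y),\quad U_2:=\sum_{z\in L_2}U(z),\quad
\Theta:=\sum_{z\in L_2}W_z\Big(\frac1{N(z)}\Big),\quad
I:=\sum_{y\in L_1}W_{x}\Big(\frac1{Z(x)N(x)}\Big).
\]
The quantity $\Theta$ controls the probability of a step into $L_3$, and $I$ is the source term of (\ref{by}). We first show that the source dominates everything else.

\begin{prop}\label{total}
If $\delta$ is small enough in terms of $\Delta$, then $U_1+U_2+\Theta\leq c\,I$.
\end{prop}

\begin{pf}
For every stopping time $t\leq\tau$ we have
\[
0\leq\EE\,\rb_t(v)=\EE\sum_{n<t}b_n(v).
\]
Hence both terms of $U(v)$ are at most a constant times the expected sum, up to time $\tau$, of the positive terms in proposition~\ref{drift}.

We sum (\ref{by}) over $L_1$ and apply proposition~\ref{lateral}. Each vertex has at most $\Delta$ lateral neighbours, so
\begin{equation}\label{e1}
U_1\leq c\,\big(I+\sqrt\delta\,U_1+\delta\,\Theta\big).
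\end{equation}

At a visit to $y$ we have $1/N(y)\leq1/Z(x)\leq2r(y)/Z(y)$. By (\ref{elem}),
\begin{equation}\label{src2}
W_y\Big(\frac1{Z(y)N(y)}\Big)\leq c\,U(y).
\end{equation}
Summing (\ref{bz}) over $L_2$ therefore gives
\begin{equation}\label{e2}
U_2\leq c\,(U_1+\delta\,\Theta).
\end{equation}

To bound $\Theta$, fix a child $z$ of $y$. A visit to $z$ at a time $n+1<\tau$ contributes at most $1/Z_n(y)$. It comes either from $y$ or from some $z'\approx z$. If $X_n=y$, then by (\ref{aty}) the conditional mean of the contribution is at most
\[
\frac{Z(z)}{N(y)Z(y)}=\frac{\rho(z)}{N(y)}+\frac1{Z(y)N(y)}\leq6\delta\,\frac{\rho(z)}{Z(y)}+\frac1{Z(y)N(y)} .
\]
If $X_n=z'$, the counter $D(z)$ does not move, so a step to $z$ with $n+1<\tau$ requires $D_n(z)\geq1/\delta$. By (\ref{Dz}), the conditional mean is then at most
\[
\frac{2Z(z)}{N(z')D(z)}\leq\frac{4\delta}{N(z')} .
\]
Summing over $n$ and $z$, and using (\ref{src2}) again, we obtain
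\begin{equation}\label{e3}
\Theta\leq c\,(U_1+\delta\,U_2+\delta\,\Theta).
\end{equation}

All these quantities are finite. For small $\delta$, (\ref{e2}) and (\ref{e3}) give $U_2+\Theta\leq c\,U_1$, and then (\ref{e1}) gives $U_1\leq c\,I$.
\end{pf}

Next we bound the source by the probability of a direct passage from $x$ to $y^{++}$.

\begin{prop}\label{source}
If $\delta$ is small enough in terms of $\Delta$, then $I\leq c\,\delta^{-1/2}\,\PP(\mathcal A)$.
\end{prop}

\begin{pf}
The quantity $I$ is the expected sum of $1/(Z_n(x)N_n(x))$ over the pairs $(n,y)$ with $n<\tau$, $y\in L_1$ and $X_n=x$. We assign each pair to the first of the following types that applies at time $n$:
\begin{enumerate}
\item $\ell(y')>\delta^{-1/2}Z(x)$ for some $y'\approx y$;
\item a child of $y$, or a child of some $y'\approx y$, has been visited;
\item neither of the above.
\end{enumerate}
Write $I=I_1+I_2+I_3$ accordingly.

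\emph{Type 1.} Here $N(x)\geq Z(x')=\ell(y')/r(y')$, so that
\[
\frac1{Z(x)N(x)}\leq\sqrt\delta\,\frac{r(y')}{Z(x)^2}.
\]
By (\ref{elem}), $I_1\leq c\sqrt\delta\,U_1$.

\emph{Type 2.} Fix $y$ and a child $z$ of $y'$, where $y'=y$ or $y'\approx y$. Suppose that $z$ is first visited at a time $t<\tau$, and let $\beta:=D_t(z)=1/\rho_t(z)\geq1/\delta$. By (\ref{Dz}), $\ell_t(y')=\beta-2\geq\beta/2$. For a pair $(n,y)$ of type 2 with $n\geq t$, we then have
\[
N_n(x)\geq Z_n(x')\geq\frac{\ell_n(y')}{3\delta}\geq\frac\beta{6\delta},
\qquad Z_n(x)\geq\sqrt\delta\,\ell_n(y')\geq\frac{\sqrt\delta\,\beta}2 .
\]
When $y'\approx y$, the second chain holds because the pair is not of type 1. When $y'=y$, both chains follow from (\ref{ZDN}) and (\ref{comp}).

Since $Z(x)\leq N(x)$, each summand is at most $Z(x)^{-3/2}N(x)^{-1/2}$. At successive visits to $x$, the weight $Z(x)$ takes distinct integer values. These pairs therefore contribute at most
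\[
\Big(\frac{6\delta}\beta\Big)^{1/2}\sum_{k\geq\sqrt\delta\beta/2}k^{-3/2}\ \leq\ \frac{c\,\delta^{1/4}}\beta\ =\ c\,\delta^{1/4}\,\rb_t(z).
\]
Each $z$ occurs for at most $\Delta+1$ vertices $y$. Hence $I_2\leq c\,\delta^{1/4}U_2$.

\emph{Type 3.} In this case $N_n(y)\leq c\,\delta^{-1/2}Z_n(x)$. Moreover $y^+$ is unvisited, and so are all its neighbours other than $y$. The conditional probability that the next three steps go to $y$, $y^+$ and $y^{++}$ is thus at least
\[
\frac{Z_n(y)}{N_n(x)}\cdot\frac1{N_n(y)}\cdot\frac1{(\Delta+1)Z_n(y)}\ \geq\ \frac{\sqrt\delta}{c\,Z_n(x)N_n(x)} .
\]
When this happens, $\mathcal A$ occurs with $\eta=n+3$ and $X_\eta=y^{++}$. The events attached to different pairs $(n,y)$ are consequently disjoint, and $I_3\leq c\,\delta^{-1/2}\PP(\mathcal A)$.

By proposition~\ref{total}, $I_1+I_2\leq c\,\delta^{1/4}I\leq I/2$ for small $\delta$. Therefore $I\leq2I_3$.
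\end{pf}

\begin{pf}[Proof of theorem~\ref{entrance}]
Fix $\delta=\delta(\Delta)$ so that propositions~\ref{total} and~\ref{source} hold. If $\eta\leq n_*$, then $\tau=\tau_0$. In that case either $\rb_\tau(v)>\delta$ for some $v\in L_1\cup L_2$, or the walk steps from $L_2$ into $L_3$ at time $\tau-1$. From a vertex $z$ and before time $\tau$, such a step has probability at most $\Delta/N(z)$. By Markov's inequality,
\[
\PP(\eta\leq n_*)\ \leq\ \frac{U_1+U_2}\delta+\Delta\,\Theta\ \leq\ c\,\delta^{-3/2}\,\PP(\mathcal A).
\]
The right side does not depend on $n_*$, and we let $n_*\to\infty$.
\end{pf}

\section{Lattices and products of trees}\label{secprod}

Condition (G) places no restriction on $H$ beyond connectedness and the degree bound. Theorem~\ref{main} can therefore be applied to the factors of (\ref{prod}) one at a time.

\medskip
\begin{pf}[Proof of theorem~\ref{lattice}]
Root $\TT_i$ at the $i$-th coordinate of $X_0$, and let $S_i$ be the supremum over $n$ of the depth of the $i$-th coordinate of $X_n$. Condition (G) holds with $\TT=\TT_i$ and $H$ the product of the other factors. Hence
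\[
\PP\Big(\max_{1\leq i\leq d}S_i\geq k\Big)\leq d\,C\,e^{-\alpha k}.
\]
All the $S_i$ are thus finite almost surely. Since the trees are locally finite and $F$ is finite, the range is finite.

On $\ZZ^d$ we have $\max_iS_i=\sup_n\Vert X_n\Vert_\infty$, which gives the upper bound. The range has at most $(2\max_iS_i+1)^d$ points, so its size has moments of all orders. For the lower bound, let the first $k$ steps all go in the same direction. Each of them has conditional probability at least $1/(2d+1)$.
\end{pf}

\end{document}
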